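# Holomorphic maps between moduli spaces of curves are covering constructions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for $g\ge 3$ every non-constant holomorphic map $\mathcal M_{g,n}\to\mathcal M_{h,m}$ sends a curve to a cover of it, branched only over its marked points. There is no restriction on $n$, $h$ or $m$. This answers McMullen's question on maps $\mathcal M_g\to\mathcal M_h$ for all $g\geq 3$.

## 1. Introduction

Lin [Li] classified the holomorphic self-maps of the spaces of $n$-point subsets of $\mathbb C$ and $\mathbb{CP}^1$ for $n>4$, and asked about maps to larger configuration spaces. Modulo automorphisms, these are moduli spaces of pointed curves of genus zero. The general problem is to find all holomorphic rules that produce one smooth pointed curve from another. We solve it when the source has genus at least three.

Let $S$ be a closed oriented surface of genus $g$ with $n\ge0$ marked points. Let $\Sigma$ be one of genus $h$ with $m\geq 0$ marked points, where $2h-2+m>0$. Write $\mathcal T$ for Teichmüller space, and $\mathrm{Mod}$ and $\mathrm{PMod}$ for the full and pure mapping class groups.

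Moduli spaces are regarded as orbifolds. Thus a holomorphic map $\mathcal M_{g,n}\to\mathcal M_{h,m}/\mathfrak S_m$ is a holomorphic map $F:\mathcal T(S)\to\mathcal T(\Sigma)$ that is equivariant for a homomorphism $\phi:\mathrm{PMod}(S)\to\mathrm{Mod}(\Sigma)$. Maps to $\mathcal M_{h,m}$ are a special case.

Let $p:\Sigma\to S$ be an orientation-preserving branched cover. Suppose that its branch values, and the images of the marked points of $\Sigma$, are marked points of $S$. Pulling back complex structures gives a holomorphic map $\sigma_p:\mathcal T(S)\to\mathcal T(\Sigma)$, called a **covering construction**. Those of degree one are the forgetful maps.

**Theorem A.** *Let $g\ge3$. Every non-constant holomorphic map $\mathcal M_{g,n}\to\mathcal M_{h,m}/\mathfrak S_m$ is a covering construction.*

The bound on $g$ is sharp, as the hyperelliptic map $\mathcal M_2\to\mathcal M_{0,6}/\mathfrak S_6$ shows. For $n=0$ we obtain the following.

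**Corollary.** *For $g\ge 3$, every non-constant holomorphic map $\mathcal M_g\to\mathcal M_h$ is induced by an unbranched cover. In particular, $g-1$ divides $h-1$, and the map lifts to an isometric embedding of Teichmüller spaces.*

Such maps with $h>g$ exist [ALS]. We also treat finite covers of moduli space.

**Theorem B.** *Let $g\ge3$ and let $\Gamma\le\mathrm{PMod}(S)$ have finite index. Let $F:\mathcal T(S)\to\mathcal T(\Sigma)$ be holomorphic and equivariant for $\phi:\Gamma\to\mathrm{Mod}(\Sigma)$. Assume:*

**(H)** *Every nontrivial power of a nonseparating Dehn twist that lies in $\Gamma$ has nontrivial image under $\phi$.*

*Then $F$ is a covering construction.*

Hypothesis (H) holds if $\phi$ is injective. By Proposition 2.1, it also holds if the induced map from $\mathcal T(S)/\Gamma$ to moduli space is proper. We do not classify maps from finite covers that violate (H).

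### Previous results

McMullen asked whether all non-constant holomorphic maps $\mathcal M_g\to\mathcal M_h$ come from covering constructions [Fa, Question 4.5]. That question also concerns maps to $\mathcal A_h$, which we do not consider. The problem with marked points is posed in [DHMS]. The best previous results are these.

* Non-constant maps $\mathcal M_{g,n}\to\mathcal M_{h,m}$ are forgetful if $g\ge6$ and $h\le2g-2$ (Antonakoudis–Aramayona–Souto [AAS]), or if $g\ge4$ and $h\le3\cdot2^{g-3}$ (De Pool–Souto [DS]).
* Holomorphic *isometric* embeddings of Teichmüller spaces of dimension at least two are covering constructions (Benirschke–Serván [BS]).
* For configuration spaces of at least five points in $\mathbb C$, Lin's problem was settled by De Pool–Huxford–Minahan–Schillewaert [DHMS], following work of Chen–Kordek–Margalit and Chen–Salter.

### Method

The papers [AAS, DS, DHMS] rely on classifying homomorphisms. We use positivity on the Deligne–Mumford boundary instead.

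Pinching a curve $\alpha\subset S$ pinches a multicurve $\hat\alpha\subset\Sigma$. Nefness of cotangent lines forces $\alpha\mapsto\hat\alpha$ to behave like taking preimages under a cover (§§2–3). This gives a nonzero equivariant map $H_1(S)\to H_1(\Sigma)$ (§4). Hodge theory and the equality case of the Schwarz lemma then produce the cover (§5). In §6 we show that (H) is automatic in Theorem A.

## 2. Behaviour at the boundary

Throughout, $g\ge3$, and $\Gamma,\phi,F$ are as in Theorem B. In this section we do not assume (H).

**Conventions.** Curves are essential, non-peripheral, simple closed curves in the complement of the marked points, up to isotopy. On $\Sigma$ we use geodesic representatives for a fixed hyperbolic metric. Homology always refers to the closed surface. The left and right sides of an oriented curve $\alpha$ are $\alpha^+$ and $\alpha^-$.

A *subsurface* $R$ is a component of the complement of a multicurve, and $\partial R$ is the set of adjacent curves. Disjoint subsurfaces may share boundary curves. The *holes* of $R$ are its marked points and the sides of curves that face it. Regarding holes as punctures, a *disc around* some of them is a disc containing those holes and no others.

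A function on a group that is left invariant under a finite-index subgroup has a *mean*, its average over the cosets. Right translation does not change the mean.

The augmented Teichmüller space $\overline{\mathcal T}(S)$ has a stratum $\mathcal T(S-\tau)=\prod_R\mathcal T(R)$ for each multicurve $\tau$, where $R$ runs over the components of $S-\tau$. The closure of this stratum is $\prod_R\overline{\mathcal T}(R)$. We write $t_\alpha$ for a smoothing parameter of the node $\alpha$. See [ACG] for these notions and for the standard facts about $\overline{\mathcal M}_{g,n}$ used below.

**Proposition 2.1.** *There are rational numbers $k(\alpha,c)\ge0$, for curves $\alpha\subset S$ and $c\subset\Sigma$, with the following properties. Put $\hat\alpha=\{c:k(\alpha,c)>0\}$ and $\hat\tau=\bigcup_{\alpha\in\tau}\hat\alpha$.*

1. *If $\tau$ is a multicurve, then $\hat\tau$ is a possibly empty multicurve. For sufficiently divisible $N$ we have $\phi(T_\alpha^N)=\prod_cT_c^{Nk(\alpha,c)}$.*
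2. *$F$ extends continuously and equivariantly to augmented Teichmüller spaces, and maps $\mathcal T(S-\tau)$ holomorphically to $\mathcal T(\Sigma-\hat\tau)$.*
3. *Near this stratum, for $c\in\hat\tau$,*
$$F^*t_c=(\text{unit})\cdot\prod_{\alpha\in\tau}t_\alpha^{k(\alpha,c)}.\tag{2.1}$$

*Proof.* For a sufficiently small finite-index subgroup $\Gamma_0\le\Gamma$, the smooth quasi-projective variety $B=\mathcal T(S)/\Gamma_0$ carries the family of pointed curves defined by $F$.

This family is algebraic. Indeed, a finite cover $M'$ of $\mathcal M_{h,m}$ has a quasi-finite morphism to a Siegel modular variety with level structure: take the Jacobian of a Galois cover of genus at least two, branched over all the marked points. We may assume that $B$ maps to $M'$. The composite is algebraic by Borel's theorem [Bo], and hence so is $B\to M'$.

Extract $N$-th roots of the smoothing parameters in the charts of $\overline{\mathcal M}_{g,n}$. For sufficiently divisible $N$ this gives a proper smooth orbifold $\overline B\supset B$, finite over $\overline{\mathcal M}_{g,n}$, with normal crossings boundary. By stable reduction, we may assume that our family extends stably over the generic points of the boundary. A family that is smooth off a normal crossings divisor, and extends stably over its generic points, extends stably everywhere [dJO, Mo].

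The smoothing parameter of a node of the extended family vanishes only on the boundary, so it is a unit times a monomial. This gives (2) and (3). The Picard–Lefschetz formula gives (1), which also shows that the exponents do not depend on the chart. ∎

By (1), $k(f\alpha,\phi(f)c)=k(\alpha,c)$ for $f\in\Gamma$. Hypothesis (H) says that $\hat\alpha\ne\emptyset$ for every nonseparating $\alpha$.

### Supports

Let $R$ be a component of $S-\tau$. A component $Z$ of $\Sigma-\hat\tau$ **moves with** $R$ if the coordinate
$$F_Z:\mathcal T(S-\tau)=\mathcal T(R)\times\mathcal T'\longrightarrow\mathcal T(Z)$$
depends nontrivially on the first factor. Let $\Sigma(R)$ be the union of the components of $\Sigma-\widehat{\partial R}$ that move with $R$.

**Lemma 2.2.**

1. *If $R$ is a component of $S-\tau$, then the components of $\Sigma-\hat\tau$ that move with $R$ are exactly the components of $\Sigma(R)$.*
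2. *If $R_1\cap R_2=\emptyset$, then $\Sigma(R_1)\cap\Sigma(R_2)=\emptyset$.*
3. *If $W\subset R$, then $\Sigma(W)\subset\Sigma(R)$.*
4. *If $\gamma$ is a curve in $R$, then each curve of $\hat\gamma$ belongs to $\widehat{\partial R}$ or lies in $\Sigma(R)$.*

*Proof.* We use the rigidity theorem for families of curves [IS, AAS]: two non-constant holomorphic maps from the universal cover of a smooth connected quasi-projective variety to a Teichmüller space coincide if they have the same monodromy.

The maps $F_Z(\cdot,z)$, for $z\in\mathcal T'$, are equivariant for one homomorphism on a finite-index subgroup of $\mathrm{PMod}(R)$. To see this, restrict to elements of $\Gamma$ supported in $R$ whose images act on $Z$ through a fixed torsion-free finite-index subgroup. Boundary twists then act trivially on $Z$, since their images fix a point of $\mathcal T(Z)$.

If one map $F_Z(\cdot,z)$ is non-constant, so are the nearby ones, and they coincide. By analytic continuation, **if $Z$ moves with $R$, then $F_Z$ is independent of $\mathcal T'$.**

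Now take $\tau=\partial R$. By continuity, each coordinate
$$F_Z:\overline{\mathcal T}(R)\times\overline{\mathcal T'}\to\overline{\mathcal T}(Z)$$
depends only on the first factor if $Z\subset\Sigma(R)$, and only on the second factor otherwise. Pinching curves outside $R$ therefore leaves the components of $\Sigma(R)$ intact, and creates no new component moving with $R$. This proves (1). Deforming or pinching inside $R$ does not affect components outside $\Sigma(R)$, which proves (3) and (4). For (2), apply (1) and the statement in bold to $\tau=\partial R_1\cup\partial R_2$. ∎

### Test curves

A **test surface** is a subsurface $W$ without marked points that is a four-holed sphere or a one-holed torus. Varying its complex structure, with the rest fixed, gives a complete curve $\overline{\mathcal M}_W\to\overline{\mathcal M}_{g,n}$. These are the test curves of Faber and of Gibney–Keel–Morrison [GKM].

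Normalize degrees so that each boundary divisor of $\overline{\mathcal M}_W$ has degree one. The cotangent line at a hole then has degree $\epsilon_W=1$ for the sphere, and $\epsilon_W=1/12$ for the torus.

Let $G_W$ be the group of mapping classes supported in $W$. The curves inside $W$ form three $G_W$-orbits for the sphere, and one for the torus.

**Lemma 2.3.** *Let the test surface $W$ be a component of $S-\tau$, and let $c\in\hat\tau$. Then*
$$e(c,W):=\epsilon_W\sum_{\text{holes }a\text{ of }W}k(a,c)\;-\sum_{\text{orbits }G_W\beta}\ \operatorname*{mean}_{f\in G_W}k(f\beta,c)\ \ge\ 0.$$
*Here a hole stands for the curve of which it is a side. If $e(c,W)>0$, then at least one side of $c$ lies in $\Sigma(W)$.*

*Proof.* The means exist because a finite-index subgroup of $G_W\cap\Gamma$ fixes $c$.

Take a slice $\mathcal T(W)\times\{z\}$ of the stratum. Choose a smooth complete curve $C\to\overline B$ covering the closure of its image, such that the branches at all persistent nodes of both families give sections over $C$. For such a node $a$, let $L_a$ be the product of the cotangent lines of its two branches. It is the pullback of the conormal line of the boundary branch $t_a=0$.

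Equation (2.1) is an equality of $\mathbb Q$-Cartier divisors along $C$. At a cusp of $C$, where a curve $\beta\subset W$ is pinched, it contains the additional factor $t_\beta^{k(\beta,c)}$. Taking degrees gives
$$\deg L_c=\sum_{\alpha\in\tau}k(\alpha,c)\deg L_\alpha-\sum_{\text{cusps }\beta}k(\beta,c)\operatorname{ord}(t_\beta).$$
The order of $t_\beta$ is the width of the cusp, which is proportional to the number of cosets representing that cusp. So after normalization the right side is $e(c,W)$.

Cotangent lines at marked points are nef on families of stable pointed curves, so $\deg L_c\ge0$. If neither component adjacent to $c$ moves with $W$, then both lines have degree zero. ∎

We will use one test surface twice. Suppose that $\beta$ separates a surface into two parts of positive genus. In each part, cut along a nonseparating curve $\gamma$, and take a disc around the holes $\beta$ and $\gamma^+$. Gluing these two pairs of pants along $\beta$ gives a four-holed sphere $W_\beta$. Its four holes are sides of nonseparating curves. Its curves outside the orbit of $\beta$ are nonseparating.

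## 3. Pairs of pants

In §§3–5 we assume (H).

**Lemma 3.1.** *Let $\alpha$ be nonseparating. Let $\beta$ be a curve in $S-\alpha$ that either does not separate $S-\alpha$, or separates it into two parts of positive genus. Then $\hat\alpha$ and $\hat\beta$ have no common curve.*

*Proof.* Fix $c\in\hat\alpha$, and let $G\le\mathrm{PMod}(S)$ be the stabilizer of $\alpha$ with an orientation. A finite-index subgroup of $G\cap\Gamma$ fixes $c$. For curves $\beta$ in $S-\alpha$ we may therefore define
$$\bar k(\beta)=\operatorname*{mean}_{f\in G}k(f\beta,c)\ge0.$$
This takes a single value $\bar k_0$ on the nonseparating curves of $S-\alpha$.

Suppose that $\beta$ separates $S-\alpha$ into parts of positive genus, and form $W_\beta$ in $S-\alpha$. Averaging $e(c,fW_\beta)\ge0$ over $f\in G$ gives $4\bar k_0-2\bar k_0-\bar k(\beta)\ge0$. Thus
$$\bar k(\beta)\le2\bar k_0.$$
Since $g\ge3$, this applies to the boundary of an unmarked one-holed torus $U\subset S-\alpha$. Averaging $e(c,fU)\ge0$ gives
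$$12\bar k_0\le\bar k(\partial U)\le2\bar k_0.$$
Hence $\bar k_0=0$, and $\bar k(\beta)=0$ for all $\beta$ in the statement. A nonnegative function with mean zero vanishes, so $k(\beta,c)=0$. ∎

For $r\ge2$, an **$r$-splitting** is a multicurve with $r$ components that cuts $S$ into two subsurfaces, its *halves*, with every curve adjacent to both. For $r=2$ we also require both halves to have positive genus. By Lemma 3.1, the multicurves $\hat\alpha$ associated with distinct curves of a splitting have no common curve.

**Lemma 3.2.** *Let $R,R'$ be the halves of a $2$-splitting or a $4$-splitting $\tau$. Each $c\in\hat\tau$ has one side in $\Sigma(R)$ and the other in $\Sigma(R')$.*

*Proof.* Let $c\in\hat\alpha$ with $\alpha\in\tau$. We choose a four-holed sphere $W\subset R$.

* For a $4$-splitting, take a disc around $\alpha$ and two other boundary holes of $R$.
* For a $2$-splitting $\{\alpha,\beta\}$, cut $R$ along a nonseparating curve $\gamma$, and take a disc around $\alpha,\beta,\gamma^+$.

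Lemma 3.1 applies to the three holes of $W$ other than $\alpha$, and to all curves inside $W$. Indeed, they are all nonseparating in $S-\alpha$, apart from $\beta$ and the curves enclosing $\alpha,\beta$ in the second case. Those separate $S-\alpha$ into parts of positive genus.

Hence $e(c,W)=k(\alpha,c)>0$, so a side of $c$ lies in $\Sigma(W)\subset\Sigma(R)$. The same holds for $R'$. Finally, $\Sigma(R)$ and $\Sigma(R')$ are disjoint. ∎

A **good pair of pants** is a genus-zero half of a $3$-splitting. It may contain marked points. Its complement has genus $g-2\ge1$.

**Lemma 3.3.** *For each good pair of pants $P$ there is a unique union $\Sigma[P]$ of components of $\Sigma-\widehat{\partial P}$ such that:*

1. *it contains exactly one side of each curve of $\widehat{\partial P}$;*
2. *it is disjoint from $\hat\gamma$ for every curve $\gamma$ that is nonseparating in the complement of $P$.*

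*Moreover, $\Sigma[P]\subset\Sigma(E)$ whenever $E\supset P$ is a half of a $2$-splitting and shares a boundary curve with $P$.*

*Proof.* Write $\partial P=\{\alpha,\gamma_1,\gamma_2\}$. Take a $2$-splitting $\{\alpha,\beta\}$ with halves $E\supset P$ and $E'$. One exists: take any one-holed torus in the complement of $P$, join it to $\alpha$ by an arc, and let $E'$ be a neighbourhood of the union on that side of $\alpha$.

Cut $E'$ along a nonseparating curve $\gamma_1'$, and let $P'$ be a disc around $\alpha$ and one side of $\gamma_1'$. Write $\partial P'=\{\alpha,\gamma_1',\gamma_2'\}$. Then $R=P\cup\alpha\cup P'$ is a half of the $4$-splitting $\{\gamma_1,\gamma_2,\gamma_1',\gamma_2'\}$, and the other half $R'$ contains $\beta$.

Lemmas 2.2(4) and 3.1 give
$$\hat\gamma_i\subset\Sigma(E),\qquad\hat\gamma_i'\subset\Sigma(E'),\qquad\hat\alpha\subset\Sigma(R),\qquad\hat\beta\subset\Sigma(R').$$
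Put $A=\Sigma(E)\cap\Sigma(R)$. By Lemma 3.2, $A$ contains exactly one side of each curve of $\hat\alpha,\hat\gamma_1,\hat\gamma_2$, and no side of a curve of $\hat\beta,\hat\gamma_1',\hat\gamma_2'$. So $A$ is a union of components of $\Sigma-\widehat{\partial P}$ satisfying (1).

Since $\Sigma$ is connected, exactly two unions satisfy (1): the two colour classes of the connected bipartite dual graph of $\widehat{\partial P}$. If $\gamma$ is nonseparating in $E'$, then $\hat\gamma\subset\Sigma(E')$. Thus $\hat\gamma$ lies in the class opposite to $A$, and it is nonempty by (H).

Any two curves in the complement of $P$ that meet once lie in a common $E'$, so their multicurves lie in the same class. Any two nonseparating curves in a connected surface are joined by a chain in which consecutive curves meet once. Hence all the $\hat\gamma$ in (2) lie in one class.

Define $\Sigma[P]$ to be the other class. It equals $A$ for every choice of $\alpha$ and $E$, which proves the last assertion. ∎

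Fix an oriented nonseparating curve $\alpha$. A good pair of pants $P$ with $\alpha\in\partial P$ orients the curves of $\hat\alpha$: we require $\Sigma[P]$ to lie on their left if $P$ lies on the left of $\alpha$, and on their right otherwise.

**Proposition 3.4.** *This orientation does not depend on $P$.*

*Proof.* Form a graph whose vertices are the good pairs of pants adjacent to $\alpha$. Join disjoint $P,P'$ if $P\cup\alpha\cup P'$ is a half of a $4$-splitting. In that case $P$ and $P'$ lie in opposite halves of a $2$-splitting $\{\alpha,\beta\}$. By Lemmas 3.2 and 3.3 they define the same orientation.

It remains to show that the graph is connected. We use a group action, in the manner of [Pu]. Every vertex is joined to an unmarked one, so it suffices to connect the unmarked vertices.

Let $C=(\gamma_1,\dots,\gamma_{g-1})$ be an ordered cut system of $S-\alpha$, so that $S-(\alpha\cup C)$ is a punctured sphere. Call a disc in this sphere a *$C$-vertex* if it is a disc around $\alpha^+$ and one side of $\gamma_1$, or around $\alpha^-$ and one side of $\gamma_2$. These discs are vertices, and every unmarked vertex is a $C$-vertex for some $C$.

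*All $C$-vertices lie in one component.* Put all the punctures on the equator, with $\alpha^+,\gamma_1^+,\gamma_1^-$ consecutive and $\alpha^-,\gamma_2^+,\gamma_2^-$ consecutive. Thin neighbourhoods of the four chords
$$[\alpha^+,\gamma_1^\pm],\qquad[\alpha^-,\gamma_2^\pm]$$
in the southern hemisphere are $C$-vertices. They lie in one component $\mathcal G$, since each of the first two is joined to each of the last two.

The pure mapping class group of the punctured sphere is generated by the twists around the chords in the northern hemisphere. These are the standard pure braid generators. Their product in a suitable order is the full twist, which is trivial on the sphere. So we may omit the chord $[\alpha^+,\alpha^-]$.

Every remaining northern chord misses one of our four southern chords. Each generator therefore fixes a vertex of $\mathcal G$, and so preserves $\mathcal G$. Every $C$-vertex is a translate of one of the four, so it lies in $\mathcal G$.

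*The component is independent of $C$.* An elementary move replaces one curve of $C$ by a curve that meets it once and misses the others. The two systems then have a vertex in common: use whichever of $\gamma_1,\gamma_2$ is unchanged, and avoid the torus in which the move takes place.

Elementary moves connect all unordered cut systems [HT, Wa]. They also realize transpositions. Any two curves of a cut system are $c_1,c_3$ in a cyclic chain $c_1,\dots,c_5$ disjoint from the other curves, and
$$(c_1,c_3)\to(c_1,c_4)\to(c_2,c_4)\to(c_2,c_5)\to(c_3,c_5)\to(c_3,c_1)$$
is a sequence of elementary moves. ∎

Thus each oriented nonseparating $\alpha$ determines an oriented multicurve $\hat\alpha$. The assignment is $\Gamma$-equivariant and respects reversal of orientation. If $P$ is a good pair of pants with oriented boundary $\alpha_1,\alpha_2,\alpha_3$, then
$$\partial\Sigma[P]=\hat\alpha_1+\hat\alpha_2+\hat\alpha_3.\tag{3.1}$$

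## 4. An equivariant map on homology

**Proposition 4.1.** *There is a nonzero $\Gamma$-equivariant linear map $u:H_1(S;\mathbb Q)\to H_1(\Sigma;\mathbb Q)$ with $u[\alpha]=[\hat\alpha]$ for all oriented nonseparating $\alpha$.*

*Proof.* Put $v(\alpha)=[\hat\alpha]$.

**Step 1: $v(\alpha)$ depends only on $[\alpha]$.** Suppose that $\alpha$ and $\alpha'$ are homologous and cobound an annulus containing a marked point. Apply (3.1) to a good pair of pants adjacent to the annulus, and to its union with the annulus. This gives $v(\alpha)=v(\alpha')$. So $v$ depends only on the isotopy class in the closed surface.

Suppose next that they cobound a subsurface of genus one. Two curves cut that subsurface into two good pairs of pants, and (3.1) again gives $v(\alpha)=v(\alpha')$. By subdividing, the same holds for any two disjoint homologous curves.

For $g\ge3$, any two homologous nonseparating curves on the closed surface are joined by a chain of homologous curves with consecutive ones disjoint ([Pu]; see also [HM]). So $v$ is a function on the primitive vectors of $H_1(S;\mathbb Z)$.

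**Step 2: $v$ is linear.** We have $v(-x)=-v(x)$. Put
$$\varepsilon(x,y)=v(x+y)-v(x)-v(y).$$
If $x,y$ form a basis of an isotropic direct summand, then $x,y,-x-y$ are represented by the boundary of a good pair of pants. Hence $\varepsilon(x,y)=0$.

Let $(a_i,b_i)$ be a symplectic basis. For $i\ne j$, both sides of
$$(a_i+b_j)+(b_i+a_j)=(a_i+b_i)+(a_j+b_j)$$
are sums of such isotropic pairs. Applying $v$ gives $\varepsilon(a_i,b_i)+\varepsilon(a_j,b_j)=0$. With three indices available, this forces $\varepsilon(a_i,b_i)=0$. So $\varepsilon(x,y)=0$ also when $\langle x,y\rangle=\pm1$.

Consider the linear map that agrees with $v$ on a symplectic basis. It is unchanged under the changes of basis
$$a_i\mapsto a_i\pm b_i,\qquad b_i\mapsto b_i\pm a_i,\qquad(a_i,b_j)\mapsto(a_i\pm a_j,\ b_j\mp b_i).$$
These generate $\mathrm{Sp}_{2g}(\mathbb Z)$, and every primitive vector belongs to a symplectic basis. So $v$ is the restriction of a linear map $u$, which is equivariant.

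**Step 3: $u\ne0$.** Suppose that $u=0$. For each oriented nonseparating $\gamma$ there is then a locally constant function $H_\gamma$ on $\Sigma-\hat\gamma$ that increases by one on crossing $\hat\gamma$ from right to left. It is unique up to a constant.

Choose disjoint oriented curves $\alpha,\beta$ with connected complement. By (H) we can choose $c\in\hat\alpha$ and $c'\in\hat\beta$. Let $\gamma$ be either $\alpha$ or an oriented nonseparating curve of $S-(\alpha\cup\beta)$. Define
$$w(\gamma)=H_\gamma(\text{left side of }c)-H_\gamma(c').$$
This makes sense by Lemma 3.1.

Let $G$ be the stabilizer in $\mathrm{PMod}(S)$ of the oriented curves $\alpha$ and $\beta$. For $\gamma\ne\alpha$, the function $f\mapsto w(f\gamma)$ on $G$ is left invariant under a finite-index subgroup. Its mean is zero, because some element of $G$ reverses $\gamma$ and $w(-\gamma)=-w(\gamma)$.

Choose a good pair of pants $P$ on the left of $\alpha$ such that $\beta$ is nonseparating in its complement. Its other boundary curves $\gamma_1,\gamma_2$ are nonseparating in $S-(\alpha\cup\beta)$. The set $\Sigma[P]$ contains the left side of $c$ and, by Lemma 3.3(2), misses $c'$. So (3.1) gives
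$$w(\alpha)+w(\gamma_1)+w(\gamma_2)=1.$$
Averaging this equation over the translates $fP$, for $f\in G$, gives $w(\alpha)=1$.

Now choose such a pair of pants on the right of $\alpha$. The corresponding equation is
$$-w(\alpha)+w(\gamma_1')+w(\gamma_2')=0.$$
Averaging gives $w(\alpha)=0$, a contradiction. ∎

## 5. From homology to a branched cover

By Poincaré duality, we regard $u$ as a flat map $H^1(X)\to H^1(Y)$ over $B=\mathcal T(S)/\Gamma_0$. Here $X$ is a point of $\mathcal T(S)$ and $Y=F(X)$, both viewed as compact pointed Riemann surfaces.

The monodromy on $H^1(X;\mathbb C)$ has finite index in $\mathrm{Sp}_{2g}(\mathbb Z)$, so it is irreducible. Hence $u$ is injective.

By the theorem of the fixed part [De], the Hodge components of the flat section $u$ are flat. Those of types $(1,-1)$ and $(-1,1)$ have nonzero kernel, so they vanish by irreducibility. Thus $u$ sends holomorphic one-forms to holomorphic one-forms.

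By Schur's lemma, $u$ multiplies the cup product by a constant $\theta$. For every holomorphic one-form $\omega$ on $X$,
$$\int_Y|u\omega|^2=\theta\int_X|\omega|^2,\tag{5.1}$$
and so $\theta>0$.

Let $\mathcal Q(X)$ be the cotangent space of Teichmüller space at $X$. It consists of the quadratic differentials with at most simple poles at the marked points and no other poles.

Rauch's variational formula says that $\langle\nabla_\mu\omega,\omega\rangle$ is a universal nonzero multiple of $\int_X\mu\,\omega^2$, for each Beltrami differential $\mu$. Since $u$ is flat, it follows that
$$dF^*\big((u\omega)^2\big)=\theta\,\omega^2.\tag{5.2}$$

The next lemma uses the idea behind Kra's theorem on abelian Teichmüller discs [Kr].

**Lemma 5.1.** *For every nonzero holomorphic one-form $\omega$ on $X$ and every $q\in\mathcal Q(Y)$,*
$$\int_Yq\,\frac{\overline{u\omega}}{u\omega}=\int_X(dF^*q)\,\frac{\bar\omega}{\omega}.\tag{5.3}$$

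*Proof.* The Teichmüller metric is the Kobayashi metric [Ro, EK], so $dF$ does not increase norms. Hence $dF[\bar\omega/\omega]$ is represented by a Beltrami differential $\nu$ with $\|\nu\|_\infty\le1$. By (5.1) and (5.2),
$$\int_Y\nu\,(u\omega)^2=\theta\int_X|\omega|^2=\int_Y|u\omega|^2.$$
This forces $\nu=\overline{u\omega}/u\omega$ almost everywhere. ∎

We recover a map of curves by comparing measures, an idea used for isometries in [Ma] and [BS]. Put $\chi(z)=\bar z/z$, with $\chi(0)=0$.

**Lemma 5.2.** *Let $\nu$ be a finite complex measure on $\mathbb C^r$. Suppose that $\int\chi(a\cdot z-t)\,d\nu(z)=0$ for all nonzero $a\in\mathbb C^r$ and all $t\in\mathbb C$. Then $\nu=0$.*

*Proof.* Let $\nu_a$ be the image of $\nu$ under $z\mapsto a\cdot z$. The hypothesis says that $\chi*\nu_a=0$. As distributions, $\bar\partial^2\chi=\bar\partial(1/z)=\pi\delta_0$. So $\nu_a=0$ for all $a\ne0$, and the Fourier transform of $\nu$ vanishes. ∎

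**Proof of Theorem B.** Let $X$ be non-hyperelliptic.

**Step 1: a holomorphic map $p:Y\to X$.** Choose a basis $\omega_0,\dots,\omega_{g-1}$ of holomorphic one-forms on $X$, and put $\eta_j=u\omega_j$. Away from finitely many points, define maps to $\mathbb C^{g-1}$ by
$$\kappa_X=(\omega_j/\omega_0)_{j\ge1},\qquad\kappa_Y=(\eta_j/\eta_0)_{j\ge1}.$$
Apply (5.3) with $q=\eta_0^2$ and $\omega=\sum_{j\geq1} a_j\omega_j-t\omega_0$. By (5.2) and Lemma 5.2,
$$(\kappa_Y)_*|\eta_0|^2=\theta\,(\kappa_X)_*|\omega_0|^2.\tag{5.4}$$
Comparing supports shows that $\kappa_Y$ takes values in the canonical curve of $X$. The canonical map of $X$ is an embedding, and $\kappa_Y$ is non-constant. So $\kappa_Y=\kappa_X\circ p$ for a non-constant holomorphic map $p:Y\to X$.

It follows that $u\omega=\rho\,p^*\omega$ for all $\omega$, where $\rho$ is a fixed nonzero meromorphic function. Equation (5.4) now says that $\sum_{p(y)=x}|\rho(y)|^2=\theta$ for almost every $x$. So $\rho$ is bounded, and hence constant.

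**Step 2: the trace $p_*$ maps $\mathcal Q(Y)$ into $\mathcal Q(X)$.** For $q\in\mathcal Q(Y)$, put
$$q'=dF^*q-(\bar\rho/\rho)\,p_*q.$$
This is an integrable meromorphic quadratic differential on $X$. By (5.3), $\int_Xq'\,\bar\omega/\omega=0$ for every $\omega\neq0$. Apply Lemma 5.2 to the measure $(\kappa_X)_*(q'\bar\omega_0/\omega_0)$. Since $\kappa_X$ is injective, we get $q'=0$. Hence $p_*q\in\mathcal Q(X)$.

**Step 3: all ramification points and marked points of $Y$ lie over marked points of $X$.** Let $x\in X$ be unmarked, with local coordinate $z$, and let $M$ be the marked divisor of $Y$. Near $p^{-1}(x)$, the vector field $\partial_z$ lifts to a meromorphic vector field $\xi_0$. By Step 2,
$$\sum_{p(y)=x}\operatorname{Res}_y(q\,\xi_0)=\operatorname{Res}_x\big((p_*q)\,\partial_z\big)=0\qquad\text{for all }q\in H^0(Y,K_Y^2(M)).$$
By Serre duality, there is a global meromorphic section $\xi$ of $T_Y(-M)$ with the principal parts of $\xi_0$ over $x$ and no other poles.

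Then $dp(\xi)$ is a holomorphic section of $p^*T_X$, which has negative degree. So $\xi=0$. Thus $\xi_0$ is a holomorphic section of $T_Y(-M)$ near $p^{-1}(x)$. This means that every point over $x$ is unramified and unmarked.

**Step 4: one cover works for all $X$.** We have shown that for each non-hyperelliptic $X$ there is a covering construction with $F(X)=\sigma_p(X)$. There are only countably many covering constructions $\mathcal T(S)\to\mathcal T(\Sigma)$. By Baire's theorem, one of them agrees with $F$ on a nonempty open set. By the identity theorem it equals $F$. ∎

## 6. Proof of Theorem A

Now let $\Gamma=\mathrm{PMod}(S)$. All nonseparating curves are equivalent under $\Gamma$. So either (H) holds and Theorem B applies, or
$$\hat\alpha=\emptyset\quad\text{for every nonseparating }\alpha.\tag{6.1}$$
We assume (6.1) and show that $F$ is constant.

We need an example of Keel [Ke], and include a short proof. A line bundle is *semiample* if some positive power is generated by its global sections.

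**Lemma 6.1.** *Let $X$ be a compact Riemann surface of genus two, and let $\Delta\subset X\times X$ be the diagonal. Then $L=\mathrm{pr}_1^*K_X(\Delta)$ is not semiample.*

*Proof.* The restriction $L|_\Delta$ is trivial. If $L^N$ were globally generated, it would therefore be trivial near $\Delta$. The same would hold with the factors exchanged. So $\mathrm{pr}_1^*K_X^N\cong\mathrm{pr}_2^*K_X^N$ near $\Delta$, and after scaling the isomorphism is the identity on $\Delta$. To first order, this is a holomorphic connection on $K_X^N$. That is impossible, because $\deg K_X^N\ne0$. ∎

By Proposition 2.1 and the normality of $\overline M_{g,n}$, the map $F$ induces a morphism of coarse spaces
$$\overline F:\overline M_{g,n}\to\overline M_{h,m}/\mathfrak S_m.$$
Let $D$ be the pullback of an ample line bundle, so that $D$ is semiample. The rational Picard group of $\overline{\mathcal M}_{g,n}$ is generated by the Hodge class, the cotangent classes and the boundary classes [AC]. Write
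$$D=a\lambda+\sum_{i=1}^ns_i\psi_i-b_0\delta_{\rm irr}-\sum_\beta b(\beta)\delta_\beta,$$
where $\beta$ runs over the topological types of separating curves. The degree of $D$ on the test curve of $W$ is nonnegative, and it is zero if $\Sigma(W)=\emptyset$.

Let $R$ be an unmarked four-holed sphere that is a half of a $4$-splitting, or an unmarked two-holed torus that is a half of a $2$-splitting. By (6.1), $\Sigma(R)$ is either empty or all of $\Sigma$. Since $g\ge3$, some $f\in\Gamma$ moves $R$ off itself. Then $\Sigma(R)$ is disjoint from $\phi(f)\Sigma(R)$ by Lemma 2.2(2). Hence
$$\Sigma(R)=\emptyset.\tag{6.2}$$

We now determine the coefficients of $D$.

1. For the four-holed sphere in (6.2), the degree is $4b_0-3b_0$. So $b_0=0$.

2. Let $\beta$ be separating. One of its sides has genus at least two. Cut that side along two curves $\gamma_1,\gamma_2$ with connected complement, and take a disc around $\beta,\gamma_1^+,\gamma_2^+$. The degree on this test surface is $b(\beta)+3b_0-3b_0$. So $b(\beta)\ge0$.

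3. Suppose that both sides of $\beta$ have positive genus. The degree on $W_\beta$ is $2b_0-b(\beta)\ge0$. So $b(\beta)=0$.

4. An unmarked one-holed torus $U$ lies in a two-holed torus as in (6.2), so $\Sigma(U)=\emptyset$. Its degree is $(a+b(\partial U))/12-b_0$. So $a=0$.

5. Fix $i$ and a smooth curve $X$ of genus two. Map $X\times X$ to $\overline{\mathcal M}_{g,n}$ as follows. The first coordinate is the $i$-th marked point. At the second coordinate, attach a fixed smooth curve of genus $g-2$ carrying the other marked points. When the coordinates coincide, a rational component bubbles off. Every node that occurs separates two parts of positive genus, so $D$ pulls back to $s_iL$. Since $L$ has positive degree on the fibres of either projection, $s_i\geq0$. By Lemma 6.1, $s_i=0$.

Thus $D=-\sum b(\beta)\delta_\beta$ with all $b(\beta)\ge0$. On a projective variety, a semiample class whose negative is effective is torsion. So $\overline F$ is constant, and hence $F$ is constant. ∎
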